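# Tight and Robust Size-Width Trade-Offs for Tree-Like Resolution on Graph Isomorphism Formulas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how large tree-like refutations of graph isomorphism formulas can become when their width is restricted and the color classes have bounded size. Berkholz, Lichter, and Vinall-Smeeth gave graphs of order $n$ whose isomorphism formula is refutable in narrow width $k$, but only in tree-like size $2^{\Omega(n^{k/2})}$. We raise this bound to $2^{\Omega(n^{k-1})}$ and prove a matching upper bound. Their trade-off tolerates width up to about $7k/5$. We give a second family for which size $2^{n^{\Omega(k)}}$ is necessary for all widths up to $n^{\Omega(1)}$. Both lower bounds carry over to plain resolution with an additive loss of three in the width. The first construction also shows that the $k$-dimensional Weisfeiler-Leman algorithm needs $\Omega(n^{k-1})$ iterations, which matches the recent upper bound of Döring and Neuen. Our proofs replace compressed grids by linear systems that simulate $k$ tokens moving through a finite automaton.

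## 1 Introduction

The difficulty of a formula for resolution depends on the resource we count, and two resources often cannot be saved at once. This paper is about width and tree-like size. We study them on the formulas $\mathsf{ISO}(G,H)$, which assert that two colored graphs are isomorphic. These formulas tie proof complexity to finite model theory. Torán and Wörz [20] proved that $\mathsf{ISO}(G,H)$ has a refutation of *narrow width* $k$ exactly if first-order logic with $k+1$ variables tells $G$ and $H$ apart.

An unsatisfiable formula in $N$ variables always has a tree-like refutation of size $2^{O(N)}$. Razborov [19] discovered that a bound on the width can force much larger ones. Such a trade-off is called *supercritical*. It is called *robust* if it survives when the width bound is relaxed. Razborov's trade-off is very robust, but his formulas are so large that it is not supercritical in terms of formula size.

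Berkholz, Lichter, and Vinall-Smeeth [3] overcame this with graph isomorphism formulas, which have size $O(n^4)$ for graphs of order $n$. Their formulas are refutable in narrow width $k$. For $1\le t\le \frac25k-1$, they obtain the tree-like size bound $2^{\Omega(n^{k/(t+1)})}$ at narrow width $k+t-1$. The exponent is thus at most $k/2$, and it falls quickly as $t$ grows. Our first result improves both features.

**Theorem 1.** *Fix integers $k\ge3$ and $1\le t\le k-1$. For every sufficiently large $n$ there are non-isomorphic colored graphs $G$ and $H$ of order at most $n$ and color class size $4$ such that*

1. *$\mathsf{ISO}(G,H)$ has a $k$-narrow refutation and a plain resolution refutation of width $k+3$, and*
2. *every $(k+t-1)$-narrow tree-like refutation of $\mathsf{ISO}(G,H)$ has size $2^{\Omega(n^{k-t})}$.*

For $t=1$ the bound is $2^{\Omega(n^{k-1})}$. For $t=4$ we get formulas refutable in plain width $k+3$ that need tree-like size $2^{\Omega(n^{k-4})}$ at this width. The corresponding statement in [3] has width $k+16$ and exponent $k/18$. Theorem 1 is optimal for bounded color classes whenever $t<k/2$.

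**Theorem 2.** *Fix integers $k\ge3$ and $t,c\ge1$, and let $\mu=\max\{k-t,\lfloor k/2\rfloor+1\}$. Let $G$ and $H$ have order at most $n$ and color class size at most $c$. If $\mathsf{ISO}(G,H)$ has a $k$-narrow refutation, then it has a $(k+t-1)$-narrow tree-like refutation of size $2^{O(n^{\mu})}$.*

The paper [3] ends by asking for a trade-off that holds far beyond width $2k$. Our next result gives one that holds up to polynomial width. Here $k$ may grow with $n$.

**Theorem 3.** *There are constants $\varepsilon>0$ and $n_0$ such that, for all $n\ge n_0$ and $3\le k\le n^\varepsilon$, there are non-isomorphic colored graphs $G$ and $H$ of order at most $n$ and color class size $4$ such that*

1. *$\mathsf{ISO}(G,H)$ has a $k$-narrow refutation and a plain resolution refutation of width $k+3$, and*
2. *every tree-like refutation of $\mathsf{ISO}(G,H)$ of narrow width at most $n^\varepsilon$ has size at least $2^{n^{\varepsilon k}}$.*

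These formulas are 4-CNFs of polynomial size. For $k=\lfloor n^\varepsilon\rfloor$ the lower bound is doubly exponential in a power of the formula size. By Theorem 2, the exponent $\varepsilon k$ is optimal up to a constant factor. Our proof gives $\varepsilon=1/600$, which we have not optimized, and it uses the probabilistic method.

**Trade-Offs and Weisfeiler-Leman.** The exponent $k/2$ in [3] is inherited from the compressed Cai-Fürer-Immerman (CFI) graphs of Grohe, Lichter, Neuen, and Schweitzer [12]. On these graphs the $k$-dimensional Weisfeiler-Leman algorithm ($k$-WL) needs $\Omega(n^{k/2})$ iterations. De Rezende, Fleming, Janett, Nordström, and Pang [7] extended this to $\Omega(n^{k/(t+1)})$ iterations of $(k+t-1)$-WL for $t<k$. In the other direction, Döring and Neuen [8] recently showed that $k$-WL stabilizes after $O(n^{k-1})$ iterations, and they list $\Omega(n^{k/2})$ as the best known lower bound. Our graphs close this gap.

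**Corollary 4.** *The graphs of Theorems 1 and 3 are distinguished by $k$-WL. On the former, $(k+t-1)$-WL needs $\Omega(n^{k-t})$ iterations to distinguish them. On the latter, $d$-WL needs at least $n^{\varepsilon k}$ iterations for every $k\le d\le n^\varepsilon$. In particular, for fixed $k\ge3$, the maximum iteration number of $k$-WL on colored graphs of order $n$ is $\Theta(n^{k-1})$.*

**Our Techniques and Token Automata.** In a compressed grid, $k$ pebbles store a counter by its residues modulo coprime numbers [12]. Neighboring rows share a modulus, which keeps them in step but wastes half of the storage. We keep the residue counter and synchronize the rows differently.

Each step of a row is a long parity equation: one variable equals the sum of many variables of the preceding step. Composing two such equations gives an equation too long to remember, so a row cannot make progress alone. Together, however, $k$ rows can follow a single violated parity of $k$ variables, by walking along their equations side by side. The rows now need no common modulus.

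This works for any automaton in which $k$ tokens read a common word. We prove a lifting theorem that turns a combinatorial obstruction in the automaton, called a *barrier*, into a lower bound on tree-like size. It needs neither the twinned graphs nor the blocking games of [3]. A plain counter then gives Theorem 1, and a counter stored through hash values gives Theorem 3.

**Further Related Work.** The paper [7] also has width versus tree-like size trade-offs that are supercritical in the formula size, and these allow the width to grow by a factor below two. The bracket formulas of Göös, Maystre, Risse, and Sokolov [10] are refutable in width $O(\log n)$ and need depth $n^{\Omega(\log n/\log w)}$ in width $w$. For $k=\Theta(\log n)$, Theorem 3 gives depth $n^{\Omega(\log n)}$ even for $w=n^\varepsilon$. Berkholz [1] proved tight round bounds for existential pebble games. Lichter and Vinall-Smeeth [16] use crossing compressed grids to get a $2^{\Omega(n^{k/2})}$ bound for homomorphism distinguishability. A preprint of OpenAI [17] encodes computations in compressed parity constraints to prove time lower bounds for WL equivalence.

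Several of our ingredients have earlier sources. Layered parity systems that propagate in one direction appear in [4, 11], where the compressed systems have arity growing with $k$. The encoding of linear systems by graphs follows [5, 2]. Computing with several automata on a common word goes back to Kozen [15], and the halving argument to Pudlák and Impagliazzo [18]. Our hash functions resemble the recursive expanders of Christiani, Pagh, and Thorup [6]. The exponent $\lfloor k/2\rfloor+1$ in Theorem 2 has a precedent for counting logic in [11].

## 2 Preliminaries

**Graphs and Formulas.** Graphs are finite, undirected, and vertex-colored. The *color class size* is the largest number of vertices of one color. We write $[k]=\{1,\dots,k\}$ and $\triangle$ for symmetric difference. Logarithms are binary.

The formula $\mathsf{ISO}(G,H)$ has a variable $x_{u,v}$ for all $u\in V(G)$ and $v\in V(H)$. Its clauses, the *axioms*, are as follows.

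- For each vertex of either graph, a *color clause* is the disjunction of the variables pairing it with a vertex of the same color.
- A *bijection clause* $\neg x_{u,v}\lor\neg x_{u',v'}$ is present if exactly one of $u=u'$ and $v=v'$ holds.
- An *edge clause* $\neg x_{u,v}\lor\neg x_{u',v'}$ is present if $u\ne u'$ and exactly one of $uu'$ and $vv'$ is an edge.

**Resolution.** The resolution rule derives $A\lor A'$ from $A\lor x$ and $A'\lor\neg x$. A refutation derives the empty clause. Its *size* is its number of nodes, and its *width* is the largest number of literals in one of its clauses. It is *tree-like* if its derivation graph is a tree.

**Definition 5 (Narrow Resolution [9]).** The *narrow rule* derives $A\lor A_1\lor\dots\lor A_m$ from an axiom $A\lor\ell_1\lor\dots\lor\ell_m$ and the clauses $A_i\lor\neg\ell_i$ for $i\in[m]$. A refutation using both rules is *$k$-narrow*, or of *narrow width* at most $k$, if all its clauses other than axioms have at most $k$ literals.

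A *plain* refutation uses only the resolution rule. If it has width $k$, it is also $k$-narrow.

**Pebble Games.** Let $\mathsf L^w$ be first-order logic with $w$ variables. The *$w$-pebble game* is played with $w$ pairs of pebbles. In each round Spoiler picks up a pair and puts one pebble on a vertex of one graph. Duplicator puts its mate on the other graph, and loses if the pebbled pairs do not form a partial isomorphism.

**Theorem 6 ([14, 20], see also [3]).** *Let $k\ge2$. An $\mathsf L^{k+1}$-sentence of quantifier depth $r$ distinguishes $G$ and $H$ if and only if Spoiler wins the $(k+1)$-pebble game in $r$ rounds. In this case $\mathsf{ISO}(G,H)$ has a $k$-narrow refutation of depth $O(r)$. Conversely, if it has a $k$-narrow refutation, then $\mathsf L^{k+1}$ distinguishes $G$ and $H$.*

**Lemma 7.** *Let $G$ and $H$ have color class size at most $c$, where $c\ge2$. A $k$-narrow refutation of $\mathsf{ISO}(G,H)$ of depth $d$ yields a tree-like $k$-narrow refutation of size at most $(c+1)^{d+1}$. It also yields a plain refutation of width at most $k+c-1$.*

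*Proof.* Every step has at most $c+1$ premises, so unfolding gives the first claim. For the second, replace each narrow step by resolving its axiom with the other premises in turn. Every intermediate clause lies within the conclusion and at most $c-1$ literals of the axiom. ∎

In the *bijective* $w$-pebble game, Duplicator announces a bijection $f$ after the pair is picked up. Spoiler then pebbles $u$ and $f(u)$ for a vertex $u$ of his choice. Spoiler wins this game if and only if $(w-1)$-WL distinguishes the graphs, and the numbers of rounds and iterations needed differ by at most $w$ [5, 13]. If he wins the ordinary game, he also wins the bijective one.

## 3 From Token Automata to Graphs

This section states the lifting theorem, constructs the graphs, and shows that $k+1$ pebbles distinguish them. We fix the alphabet $\Sigma=\{0,1,\#,\triangleright\}$.

**Definition 8 (Token Automaton).** A *$k$-token automaton* consists of a finite set $Q$ of states, two *sinks* $z_0,z_1\notin Q$, a partial map $\delta\colon Q\times\Sigma\to Q\cup\{z_0,z_1\}$, and a set $I=\{\iota_1,\dots,\iota_k\}$ of $k$ initial states. It is *successful* if some word leads $\iota_1$ to $z_1$ and every other initial state to $z_0$.

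A letter $b$ *applies* to $Y\subseteq Q$ if $\delta(q,b)$ is defined for all $q\in Y$. Then $\delta(Y,b)$ denotes the set of elements that have an odd number of preimages in $Y$. In other words, two tokens that meet cancel.

**Definition 9 (Barrier).** A *$w$-barrier of length $R$* is a chain $\mathcal K_0\subseteq\dots\subseteq\mathcal K_R$ of families of subsets of $Q$ with the following properties.

- **(B1)** $I\in\mathcal K_0$, and $\mathcal K_R$ contains no singleton and no nonempty proper subset of $I$.
- **(B2)** If $Y,Y'\in\mathcal K_r$ and $|(Y\cup Y')\setminus I|\le w$, then $Y\triangle Y'\in\mathcal K_r$.
- **(B3)** If $r<R$, $Y\in\mathcal K_r$, and $b$ applies to $Y$, then $\delta(Y,b)\in\mathcal K_{r+1}$. In particular, $\delta(Y,b)$ contains no sink.

One should think of $\mathcal K_r$ as containing every parity that $w$ pebbles could establish in $r$ stages.

**Theorem 10 (Lifting).** *Let $3\le k<w$ and $R\ge2$. Given a successful $k$-token automaton with a $w$-barrier of length $R$, there are graphs $G$ and $H$ of order $O(|Q|w^3)$ and color class size $4$ such that*

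1. *Spoiler wins the $(k+1)$-pebble game on $G,H$,*
2. *every $(w-1)$-narrow tree-like refutation of $\mathsf{ISO}(G,H)$ has size at least $2^{R-2}$, and*
3. *Duplicator survives $R-1$ rounds of the bijective $w$-pebble game on $G,H$.*

The three assertions are Lemmas 12, 17, and 18 below.

**Points and Lines.** Let $\Delta=2w$, and choose a prime $p$ with $4(\Delta+1)\le p\le8(\Delta+1)$. The set of *points* is $\Omega=\{0,\dots,\Delta\}\times\mathbb F_p$. Number the letters by $0,\dots,3$. For a point $\omega=(i,j)$ and a letter $b$, define the *line*
$$\lambda(\omega,b)=\{(x,\;j+(4i+b)(x-i)) : 0\le x\le\Delta\}.$$
Its *head* is $\omega$. Its other points, taken in a fixed order, are its *tail points* $\omega_1,\dots,\omega_\Delta$.

The slope determines $i$ and $b$, so different pairs $(\omega,b)$ give different lines. Two lines share at most one point. Consequently:

> $(\ast)$ In any set of at most $2w$ lines, each line has a tail point that lies on none of the others.

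**The Linear System.** For $q\in Q$ and $\omega\in\Omega$ we take a *main variable* $y(q,\omega)$ over $\mathbb F_2$, and say that it *lies over* $\omega$. We let $y(z_0,\omega)$ and $y(z_1,\omega)$ stand for the constants $0$ and $1$. There are two kinds of equations, which we call *blocks*.

- For each line $\lambda=\lambda(\omega,b)$ and each $q$ with $\delta(q,b)$ defined, the *transition block* $(q,\lambda)$ is
$$y(q,\omega_1)+\dots+y(q,\omega_\Delta)=y(\delta(q,b),\omega).$$
Its line is $\lambda$.
- For each point $\omega$, the *source block* is $y(\iota_1,\omega)+\dots+y(\iota_k,\omega)=0$. We declare $\lambda(\omega,0)$ to be its line.

All variables of a block lie over points of its line. We split each block $v_1+\dots+v_m=v$ into a *chain* of *links*
$$s_{j-1}+v_j=s_j\qquad(j\in[m]).$$
Here $s_0$ stands for $0$, $s_m$ stands for $v$, and $s_1,\dots,s_{m-1}$ are auxiliary variables private to the block. Each link has at most three variables, and at least one of them is auxiliary. A solution of a block extends uniquely to a solution of its chain.

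**The Graphs.** The vertices of $H$ are the pairs $(E,\sigma)$ of a link $E$ and a solution $\sigma$ of $E$. The vertices of $G$ are defined likewise, after all constants have been replaced by $0$. The color of $(E,\sigma)$ is $E$.

Two assignments are *compatible* if they agree on their common variables. In both graphs, $(E,\sigma)$ and $(E',\sigma')$ are adjacent if $E\ne E'$, the two links share a variable, and $\sigma$ and $\sigma'$ are compatible. There are $O(w^2)$ lines, so the order is $O(|Q|w^3)$.

Call $x_{u,v}$ *proper* if $u$ and $v$ have the same color, say $u=(E,\sigma)$ and $v=(E,\sigma')$. Its *link* is then $E$, and its *shift* is the solution $\sigma+\sigma'$ of $E$.

**Lemma 11.** *In a color clause for a vertex of color $E$, every solution of $E$ is the shift of exactly one variable. If $\neg x\lor\neg x'$ is an axiom and $x,x'$ are proper, then their shifts are incompatible.*

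*Proof.* The solutions of $E$ form a coset of the homogeneous solutions, which gives the first claim. The two variables of a bijection clause have the same link and different shifts. Finally, adding compatible shifts to two assignments does not change whether they are compatible. So it preserves both adjacency and non-adjacency. ∎

**Lemma 12.** *Spoiler wins the $(k+1)$-pebble game on $G,H$.*

*Proof.* Spoiler only pebbles vertices $(E,0)$ of $G$. Two such vertices are adjacent whenever their links are distinct and share a variable. So Duplicator must answer with pairwise compatible solutions of the pebbled links, and the pebbles give values to the variables of these links. With one spare pebble, Spoiler can *move* a pebble to another link while keeping the value of a shared variable: he places the spare pebble and then lifts the old one.

Let $b_1\dots b_T$ be a word witnessing success, and let $q_i(\tau)$ be the element reached from $\iota_i$ after $\tau$ letters. Spoiler *holds* $(\tau,\omega)$ if, for each $i\in[k]$, pebble $i$ gives a value to $y(q_i(\tau),\omega)$, and these $k$ values sum to $1$. He holds $(T,\omega)$ from the start, because the terms are constants.

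Suppose that he holds $(\tau,\omega)$ with $\tau\ge1$. Let $\lambda=\lambda(\omega,b_\tau)$, and write $s^i_j$ for the terms $s_j$ in the chain of $(q_i(\tau-1),\lambda)$. He moves pebble $i$ to the last link of this chain, for each $i$ in turn. Now $\sum_i s^i_\Delta=1$.

Whenever the pebbles are on the $j$-th links and $\sum_i s^i_j=1$, either $\sum_i y(q_i(\tau-1),\omega_j)=1$ or $\sum_i s^i_{j-1}=1$. In the first case he holds $(\tau-1,\omega_j)$. In the second case $j>1$, and he moves all pebbles to the preceding links. So he eventually holds $(0,\omega')$ for some point $\omega'$.

He then walks along the source chain at $\omega'$. After pebbling its $j$-th link, he lifts pebble $j$ and the pebble on the preceding link. The value of $s_j$ must be the sum of the first $j$ held values. At the last link this requires $s_k=1$, whereas $s_k$ is the constant $0$. ∎

## 4 Barriers and Tree-Like Size

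We now use the barrier to answer the queries of a refutation. The strategy keeps a level $r$, which starts at $R-1$. It lowers the level only when it has a real choice between two answers.

**Sound Assignments.** Let $\Lambda$ be a set of lines and let $0\le r<R$. Put $r(\omega)=r+1$ if $\omega$ is the head of a line in $\Lambda$, and $r(\omega)=r$ otherwise. A partial assignment $\alpha$ to the main variables is *$(\Lambda,r)$-sound* if
$$\sum_{q\in Y}\alpha(y(q,\omega))=0$$
for every point $\omega$ and every $Y\in\mathcal K_{r(\omega)}$ such that all these variables are assigned. By (B1), a sound assignment satisfies every source block that it assigns completely.

**Definition 13 (Position).** A *position* $(X,\Lambda,r,\alpha)$ consists of a set $X$ of at most $w$ blocks, a set $\Lambda$ of at most $w$ lines, a *level* $0\le r<R$, and a $(\Lambda,r)$-sound assignment $\alpha$. The domain of $\alpha$ consists of those main variables of blocks in $X$ that lie over $\bigcup\Lambda$. We require that $\alpha$ satisfies every block of $X$ whose line is in $\Lambda$. The position is *full* if the line of every block of $X$ is in $\Lambda$.

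The next lemma is the core of the argument. It says that a transition block can either be repaired at a point of our choice or is satisfied automatically.

**Lemma 14.** *Let $X$ be a set of at most $w$ blocks. Let $\alpha$ be $(\Lambda,r)$-sound and assign only main variables of blocks in $X$.*

1. *$\alpha$ extends soundly to any further main variable of a block in $X$.*
2. *Let $B=(q,\lambda)\in X$ with $\lambda\in\Lambda$, and let $\omega^*$ be a tail point of $\lambda$ on no other line of $\Lambda$. Suppose that $y(q,\omega^*)$ is unassigned. Suppose also that every assigned variable over $\omega^*$ belongs to a completely assigned and satisfied transition block with line $\lambda$. Then $\alpha$ extends soundly to the main variables of $B$ so that $B$ is satisfied.*

*Proof.* (1) Let $y(q,\omega)$ be the new variable. Let $Z$ consist of $q$ and the states already assigned over $\omega$. Each block contributes at most one state outside $I$, so $|Z\setminus I|\le w$. Every $Y\in\mathcal K_{r(\omega)}$ with $q\in Y\subseteq Z$ prescribes a value for the new variable. For two such sets $Y,Y'$, the set $Y\triangle Y'$ is in $\mathcal K_{r(\omega)}$ by (B2) and is already assigned over $\omega$. Hence both prescribe the same value.

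(2) Assign the missing variables of $B$ using (1), and suppose that $B$ is now violated. Let $\lambda=\lambda(\omega,b)$, and note that $r(\omega^*)=r$. We claim that no $Y\in\mathcal K_r$ containing $q$ is completely assigned over $\omega^*$. Given the claim, flipping $y(q,\omega^*)$ preserves soundness and satisfies $B$.

Assume that $Y$ is such a set. For each $q'\in Y\setminus\{q\}$, the block $(q',\lambda)$ exists and is completely assigned and satisfied. In particular $b$ applies to $Y$. The sum of the blocks $(q',\lambda)$ over all $q'\in Y$ is the equation
$$\sum_{j=1}^{\Delta}\ \sum_{q'\in Y}y(q',\omega_j)=\sum_{q'\in\delta(Y,b)}y(q',\omega).$$
Each inner sum on the left is $0$ by soundness. The right side is $0$ too, since $\delta(Y,b)\in\mathcal K_{r+1}$ by (B3) and $r(\omega)=r+1$. So this equation holds. All its summands other than $B$ hold, and therefore $B$ holds, a contradiction. ∎

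For a position and a block $B\in X$, let $\mathrm{Sol}(B)$ be the set of solutions of the chain of $B$ that are compatible with $\alpha$. This set is nonempty. Indeed, a transition block whose line is not in $\Lambda$ has at most $w<\Delta$ assigned variables. A source block is either unassigned or completely assigned and satisfied.

**Lemma 15.** *The following moves are possible from every position $(X,\Lambda,r,\alpha)$.*

- **Forget.** *Pass to a subset of $X$ and restrict $\alpha$. The sets $\mathrm{Sol}(B)$ of the remaining blocks do not change.*
- **Add.** *If $|X|<w$, add any block $B$ to $X$ and extend $\alpha$, keeping $\Lambda$ and $r$.*
- **Commit.** *If $r\ge1$, $B\in X$, and $\sigma\in\mathrm{Sol}(B)$, pass to a full position $(X,\Lambda',r-1,\alpha')$ with $\alpha'\supseteq\alpha$ in which $\mathrm{Sol}(B)=\{\sigma\}$.*

*Proof.* Forget is immediate.

For Add, we may assume $B\notin X$. Unless $B$ is a transition block with line in $\Lambda$, we assign its variables over $\bigcup\Lambda$ by Lemma 14(1). So let $B=(q,\lambda)$ with $\lambda\in\Lambda$. By $(\ast)$, choose a tail point $\omega^*$ of $\lambda$ that lies on no other line of $\Lambda$ and on no other line of a block in $X$. Every assigned variable over $\omega^*$ then belongs to a transition block in $X$ with line $\lambda$. Such a block is satisfied and differs from $B$. Thus Lemma 14(2) applies.

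For Commit, let $\Lambda'$ be the set of lines of the blocks in $X$. The assignment $\alpha$ is $(\Lambda',r-1)$-sound, because it respects $\mathcal K_r$ at every point. First extend it by the values of $\sigma$ on the main variables of $B$. The new variables lie over points where nothing was assigned before. Over each such point we assign either one state, or the set $I$ with sum $0$. By (B1), soundness is preserved.

Now complete the other blocks whose lines are not in $\Lambda$, one at a time. For a source block use Lemma 14(1). For a transition block with line $\lambda$, use $(\ast)$ to choose a tail point $\omega^*$ on no other line of $\Lambda\cup\Lambda'$. Then $\omega^*\notin\bigcup\Lambda$. So every assigned variable over $\omega^*$ stems from a block completed earlier in this move, and that block is a transition block with line $\lambda$. Lemma 14(2) applies with $\Lambda'$ and $r-1$. ∎

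**Falsifying Clauses.** Let $x$ be a proper variable of $\mathsf{ISO}(G,H)$. A block $B\in X$ *falsifies* $x$ if no member of $\mathrm{Sol}(B)$ is compatible with the shift of $x$. It *falsifies* $\neg x$ if every member of $\mathrm{Sol}(B)$ extends that shift. An improper variable always counts as falsified, and its negation never does.

A position falsifies a clause if it falsifies all its literals. Add and Commit only shrink the sets $\mathrm{Sol}(B)$, so falsified literals stay falsified under these moves.

**Lemma 16.** *A position of level at least $1$ falsifies no axiom, and it never falsifies both $x$ and $\neg x$.*

*Proof.* A Commit move provides a common solution $\theta$ of the chains of $X$ that restricts to a member of every $\mathrm{Sol}(B)$. If $X$ is empty, let $\theta$ be empty. If $\neg x$ is falsified, then $\theta$ extends the shift of $x$. If a proper $x$ is falsified, then $\theta$ is incompatible with its shift. This excludes complementary literals. By Lemma 11 it also excludes bijection and edge clauses.

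Consider a color clause for the color $E$. Some solution of $E$ is compatible with $\theta$. This is clear if the block of $E$ is in $X$, and otherwise $E$ has an auxiliary variable that $\theta$ leaves unassigned. The variable of the clause with this shift is not falsified. ∎

**Lemma 17.** *Every $(w-1)$-narrow tree-like refutation $\pi$ of $\mathsf{ISO}(G,H)$ has size at least $2^{R-2}$.*

*Proof.* We walk from the root of $\pi$ towards the leaves. We maintain a position with $|X|\le w-1$ and $r\ge1$ that falsifies the current clause $C$. At the root we take $X=\Lambda=\emptyset$ and $r=R-1$. The walk stops when $r=1$.

Suppose that $r\ge2$. By Lemma 16, $C$ is not an axiom. We show that, after at most one Add move, one of two things happens. Either a premise of $C$ is falsified, or there is a *fork*: two different premises, each of which can be falsified by a Commit move.

*Case 1: $C$ is derived by resolution, or by a narrow step whose axiom is a bijection or edge clause.* There are a variable $x$ and two premises $C_0,C_1$ such that falsifying $x$ in addition to $C$ falsifies $C_0$, and falsifying $\neg x$ in addition to $C$ falsifies $C_1$. This is clear if one literal is resolved. Otherwise the axiom is $\neg x\lor\neg x'$, and the other premises are $C_0=A_1\lor x$ and $C_1=A_2\lor x'$. Here a block that falsifies $\neg x$ also falsifies $x'$, by Lemma 11.

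If $x$ is improper, then $C_0$ is already falsified. Otherwise add the block $B$ containing the link of $x$. If $B$ falsifies neither $x$ nor $\neg x$, then one member of $\mathrm{Sol}(B)$ extends the shift of $x$ and another is incompatible with it. This is a fork.

*Case 2: $C$ is derived by a narrow step whose axiom is a color clause.* Let $E$ be its color, and add the block $B$ containing $E$. For $\sigma\in\mathrm{Sol}(B)$, let $x_\sigma$ be the variable of the color clause with shift $\sigma|_E$. Committing to $\sigma$ would falsify both $C$ and $\neg x_\sigma$ at level $r-1\ge1$. By Lemma 16, $x_\sigma$ is not a literal of $C$. So it is resolved in this step, with a premise $A_i\lor\neg x_\sigma$.

If all $\sigma$ give the same variable $x_\sigma$, then this premise is already falsified. Otherwise we have a fork.

At a fork we commit so as to reach the premise with the smaller subtree. In every case the new clause is falsified at level at least $1$. So it is not an axiom and has at most $w-1$ literals. We keep one falsifying block per literal and forget the rest.

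Since $\pi$ is finite, the walk reaches level $1$. The level drops only at forks, so it passes $R-2$ of them. Each fork at least halves the size of the current subtree. ∎

**Lemma 18.** *Duplicator survives $R-1$ rounds of the bijective $w$-pebble game on $G,H$.*

*Proof.* Duplicator keeps a full position, initially of level $R-1$, whose blocks are those containing a pebbled link. The shift of each pebbled pair agrees with the unique solution of its block. By Lemma 11, the pebbled pairs then form a partial isomorphism.

When a pair is picked up, she forgets its block unless another pebble uses it. For each block $B$ separately, she considers adding $B$ and committing to some $\sigma_B\in\mathrm{Sol}(B)$. Her bijection maps $(E,\sigma)$ to $(E,\sigma+\sigma_B|_E)$ for the links $E$ of $B$. She then carries out the two moves for the block that Spoiler selects. Each round costs one level. ∎

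This completes the proof of Theorem 10.

## 5 The Tight Lower Bound with Counters

Our first automaton counts modulo $k$ coprime numbers.

**Lemma 19.** *Fix $k\ge3$ and $1\le t\le k-1$. For every $m\ge2$ there is a successful $k$-token automaton with $O(m)$ states and a $(k+t)$-barrier of length $m^{k-t}$.*

*Proof.* Let $T=m^{k-t}$ and $p_i=1+i\cdot k!\cdot m$ for $i\in[k]$. These numbers are pairwise coprime, since a prime dividing two of them would divide $k!\,m$. The states are the $\iota_i$ and the pairs $(i,a)$ with $a\in\mathbb Z/p_i\mathbb Z$. The only transitions are
$$\delta(\iota_i,\triangleright)=(i,0),\qquad\delta((i,a),0)=(i,a+1),$$
together with $\delta((i,T\bmod p_i),\#)$, which is $z_1$ for $i=1$ and $z_0$ otherwise. The word $\triangleright0^T\#$ witnesses success.

Let $c(\tau)=\{(i,\tau\bmod p_i):i\in[k]\}$. Any $k-t$ of the moduli have product greater than $T$. So for $0\le\tau<\tau'\le T$, the sets $c(\tau)$ and $c(\tau')$ share fewer than $k-t$ states, that is,
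$$|c(\tau)\cup c(\tau')|>k+t.\tag{1}$$

For $r\le T$, let $\mathcal K_r$ consist of $\emptyset$, $I$, and the sets $c(\tau)$ and $I\cup c(\tau)$ with $0\le\tau<r$. Property (B1) is clear. By (1), the hypothesis of (B2) fails for two sets involving different values of $\tau$. In all other cases their symmetric difference is in $\mathcal K_r$.

For (B3), no letter applies to $I\cup c(\tau)$. Only $\triangleright$ applies to $I$, and it yields $c(0)$. For $\tau<T$ we have $c(\tau)\ne c(T)$. So only the letter $0$ applies to $c(\tau)$, and it yields $c(\tau+1)$. ∎

## 6 The Robust Lower Bound with Hashing

With many pebbles, the sets $c(\tau)$ above can be added to one another, and this creates shortcuts. We therefore store the counter through hash values, chosen so that a sum of many token sets is large. To increment the counter, the word spells out its current value. Each token checks the claimed value against its own hash and computes the hash of the successor.

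### 6.1 Hashing Words Letter by Letter

Given tables $F_{i,m}\colon[N]\times\{0,1\}\to[N]$ for $i\in[k]$ and $m\in[D]$, we define maps $g_i$ on binary words of length at most $D$. The empty word $\epsilon$ has $g_i(\epsilon)=1$, and
$$g_i(hb)=F_{i,|h|+1}(g_i(h),b).$$
A word $h$ in a set $A$ is *isolated in row $i$* if $g_i(h)\ne g_i(h')$ for all other $h'\in A$.

**Lemma 20.** *Let $k,D,M,\beta$ be positive integers with $64(D+1)\le\beta k$, and let $N=2^\beta k(D+1)^2M^2$. There are tables such that every nonempty set of at most $M$ words of a common length at most $D$ contains a word that is isolated in at least $7k/8$ rows.*

*Proof Sketch.* Random tables create few new collisions inside any small prefix tree. A collision between two prefixes costs at most the number of words below the lighter one, and summing these costs gives the bound. The full proof is in Appendix A. ∎

### 6.2 Wrong Letters Do Not Help

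Let $3\le k<w$ and $M=2w$, and fix tables as in Lemma 20. We read words as binary numbers with the least significant bit first. Let $h^+$ be the word of length $|h|$ that represents $h+1$ modulo $2^{|h|}$. Let $\gamma(h)=1$ if $h$ contains no zero, and $\gamma(h)=0$ otherwise. Then $(hb)^+=h^+\,(b\oplus\gamma(h))$ and $\gamma(hb)=\gamma(h)\cdot b$.

**The Automaton.** The states are the $\iota_i$ and the tuples in $[k]\times\{0,\dots,D\}\times\{0,1\}\times[N]^3$. For $b\in\{0,1\}$ and $m<D$, the transitions are
$$\begin{aligned}
\delta(\iota_i,\triangleright)&=(i,0,1,g_i(0^D),1,1),\\
\delta((i,m,\gamma,a,a',a''),b)&=(i,\,m+1,\,\gamma b,\,a,\,F_{i,m+1}(a',b),\,F_{i,m+1}(a'',b\oplus\gamma)),\\
\delta((i,D,0,a,a,a''),\#)&=(i,0,1,a'',1,1).
\end{aligned}$$
In addition, $\delta((i,D,1,a,a,a''),\#)$ is $z_1$ for $i=1$ and $z_0$ otherwise. Note that $\#$ requires the fourth and fifth entries to be equal.

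A *configuration* is a pair $(x,h)$ of binary words with $|x|=D$ and $|h|\le D$. Its *value* is the number $x$. Its set of states is
$$c(x,h)=\{(i,\,|h|,\,\gamma(h),\,g_i(x),\,g_i(h),\,g_i(h^+)):i\in[k]\}.$$

A bit $b$ leads from $c(x,h)$ to $c(x,hb)$ if $|h|<D$. The letter $\#$ leads from $c(x,x)$ to $c(x^+,\epsilon)$ if $x\neq1^D$, and to the sinks if $x=1^D$. So the automaton is successful: read $\triangleright$, and then read $x\#$ for all $x$ in increasing order.

For a set $S$ of configurations, let $c(S)$ be the symmetric difference of the sets $c(x,h)$ with $(x,h)\in S$.

**Lemma 21.** *Let $S$ be a nonempty set of at most $2w$ configurations. Some member of $S$ has at least $3k/4$ states that belong to no other member. Moreover, $|c(S)|\ge k|S|/2$.*

*Proof.* Configurations with different $|h|$ share no state, so for the first claim we may assume that $|h|$ is constant on $S$. Among the first components, choose a word $x$ isolated in at least $7k/8$ rows. Among the words $h$ with $(x,h)\in S$, choose one isolated in at least $7k/8$ rows. In at least $3k/4$ rows both are isolated, and there the state of $(x,h)$ belongs to no other member.

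Removing such members one by one shows that at least $3k|S|/4$ distinct states occur. There are $k|S|$ occurrences in total. Hence at least $k|S|/2$ states occur exactly once. ∎

**Lemma 22.** *The automaton has a $w$-barrier of length $2^D$.*

*Proof.* Let $\mathcal K_r$ consist of the sets $c(S)$ and $I\cup c(S)$, where $|S|\le w$, $|c(S)|\le w$, and all members of $S$ have value less than $r$. The set $S$ may be empty. Property (B1) follows from Lemma 21 and $k\ge3$.

For (B2), let $S$ and $S'$ represent the two sets. Then $c(S)\triangle c(S')=c(S\triangle S')$ has at most $w$ elements, and $|S\triangle S'|\le2w$. Lemma 21 gives $|S\triangle S'|\le2w/k\le w$, as required.

For (B3), only $\triangleright$ is defined on initial states, and it is defined nowhere else. It maps $I$ to $c(0^D,\epsilon)$, which has value $0$. So it remains to consider a letter $b\ne\triangleright$ that applies to $Y=c(S)\in\mathcal K_r$, where $r<2^D$.

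Call $(x,h)$ *ready* if $b$ is a bit and $|h|<D$, or if $b=\#$ and $h=x$. The letter $b$ is defined on all states of a ready configuration. It is defined on at most $k/8$ states of any other configuration. Indeed, the only case with a nonzero count is $b=\#$ and $|h|=D$, and there we apply Lemma 20 to $\{x,h\}$.

Suppose that some members of $S$ are not ready, and apply Lemma 21 to the set of these members. One of them has a state on which $b$ is undefined and which belongs to no other member that is not ready. This state cannot belong to a ready member either. So it lies in $Y$, although $b$ applies to $Y$, a contradiction.

Thus all members of $S$ are ready. Their values are at most $2^D-2$, so each has a successor configuration under $b$, whose value is larger by at most one. The map $\delta(\cdot,b)$ commutes with symmetric differences, so $\delta(Y,b)=c(S')$ for the set $S'$ of these successors. We have $|S'|=|S|$ and $|\delta(Y,b)|\le|Y|\le w$. Hence $\delta(Y,b)\in\mathcal K_{r+1}$. ∎

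## 7 Tight and Robust Trade-Offs

We now assemble the main results. In both lower bounds, Assertion 1 follows from Theorem 10(1), Theorem 6, and Lemma 7 with $c=4$.

*Proof of Theorem 1.* Apply Theorem 10 with $w=k+t$ to the automaton of Lemma 19. The graphs have order $O(m)$, so we can choose $m=\Theta(n)$ such that the order is at most $n$. The barrier has length $R=\Omega(n^{k-t})$. ∎

*Proof of Theorem 3.* Let $\varepsilon=1/600$ and
$$w=\lfloor n^\varepsilon\rfloor+1,\qquad\beta=\lfloor(\log n)/8\rfloor,\qquad D=\lfloor\beta k/64\rfloor-1.$$
The following estimates hold for all $n\ge n_0$, with $n_0$ independent of $k$.

We have $D\ge1$ and $N=O(2^\beta\beta^2w^5)$. So the automaton of Section 6.2 has $O(kDN^3)=O(8^\beta\beta^7w^{17})$ states. The graphs of Theorem 10 then have order $O(n^{3/8}(\log n)^7w^{20})$, which is at most $n$.

Moreover, $D\ge\frac{k}{512}\log n-\frac k{64}-2$. The barrier of Lemma 22 therefore has length
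$$R=2^D\ge n^{k/550}\ge n^{\varepsilon k}+w+2.$$
Now apply Theorem 10(2). ∎

*Proof of Corollary 4.* The first three statements follow from Theorem 10(1) and (3) and the values of $R$ above. If $k$-WL is stable on both graphs after $r$ iterations and does not distinguish them after $r+1$, then it never does. So for $t=1$ it needs $\Omega(n^{k-1})$ iterations to stabilize on one of the two graphs. Döring and Neuen [8] prove that $k$-WL stabilizes after $O(n^{k-1}/(k-2)!+n^{k-2})$ iterations for every $k\ge3$. ∎

The upper bound rests on a bound for quantifier depth.

**Lemma 23.** *Let $k,t,c,\mu,G,H$ be as in Theorem 2. If $\mathsf L^{k+1}$ distinguishes $G$ and $H$, then so does an $\mathsf L^{k+t}$-sentence of quantifier depth $O(n^\mu)$.*

*Proof Sketch.* Among many newly definable relations, two must look alike on most of their coordinates. Comparing them defines a new relation of smaller arity, and we use induction on the arity. The full proof is in Appendix B. ∎

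Theorem 2 follows from Theorem 6, Lemma 23, and Lemma 7.

**Conclusion and Open Questions.** For bounded color classes and $t<k/2$, the worst-case tree-like size at narrow width $k+t-1$, over formulas refutable in narrow width $k$, is $2^{\Theta(n^{k-t})}$. For much larger width the exponent of $n$ remains linear in $k$, but we have not determined the constant: it lies between $1/600$ and $1/2$. Can a barrier reach $1/2$, and can the width range be extended to $n^{1-o(1)}$? We also leave open whether Theorem 2 holds for unbounded color classes, and whether the tables of Lemma 20 can be made explicit.

## References

1. C. Berkholz. The propagation depth of local consistency. *CP*, 2014.
2. C. Berkholz and M. Grohe. Limitations of algebraic approaches to graph isomorphism testing. *ICALP*, 2015.
3. C. Berkholz, M. Lichter, and H. Vinall-Smeeth. Supercritical size-width tree-like resolution trade-offs for graph isomorphism. *MFCS*, 2025. arXiv:2407.17947.
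4. C. Berkholz and J. Nordström. Near-optimal lower bounds on quantifier depth and Weisfeiler-Leman refinement steps. *LICS*, 2016.
5. J. Cai, M. Fürer, and N. Immerman. An optimal lower bound on the number of variables for graph identification. *Combinatorica* 12(4), 1992.
6. T. Christiani, R. Pagh, and M. Thorup. From independence to expansion and back again. *STOC*, 2015.
7. S. F. de Rezende, N. Fleming, D. A. Janett, J. Nordström, and S. Pang. Truly supercritical trade-offs for resolution, cutting planes, monotone circuits, and Weisfeiler-Leman. *STOC*, 2025. arXiv:2411.14267.
8. S. Döring and D. Neuen. The classical Weisfeiler-Leman algorithm stabilizes in $O(n)$ rounds. arXiv:2609.17364, 2026.
9. N. Galesi and N. Thapen. Resolution and pebbling games. *SAT*, 2005.
10. M. Göös, G. Maystre, K. Risse, and D. Sokolov. Supercritical tradeoffs for monotone circuits. *STOC*, 2025. arXiv:2411.14268.
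11. M. Grohe, M. Lichter, and D. Neuen. The iteration number of the Weisfeiler-Leman algorithm. *LICS*, 2023.
12. M. Grohe, M. Lichter, D. Neuen, and P. Schweitzer. Compressing CFI graphs and lower bounds for the Weisfeiler-Leman refinements. *FOCS*, 2023.
13. L. Hella. Logical hierarchies in PTIME. *Inf. Comput.* 129(1), 1996.
14. N. Immerman. Upper and lower bounds for first order expressibility. *J. Comput. Syst. Sci.* 25(1), 1982.
15. D. Kozen. Lower bounds for natural proof systems. *FOCS*, 1977.
16. M. Lichter and H. Vinall-Smeeth. An almost-tight size lower bound for bounded treewidth homomorphism-distinguishability. arXiv:2611.03579, 2026.
17. OpenAI. Unconditional time lower bounds for Weisfeiler–Leman equivalence. Preprint, github.com/openai/math, 2026.
18. P. Pudlák and R. Impagliazzo. A lower bound for DLL algorithms for $k$-SAT. *SODA*, 2000.
19. A. A. Razborov. A new kind of tradeoffs in propositional proof complexity. *J. ACM* 63(2), 2016.
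20. J. Torán and F. Wörz. Number of variables for graph differentiation and the resolution of graph isomorphism formulas. *ACM Trans. Comput. Log.* 24(3), 2023.

## A Proof of Lemma 20

Choose all table entries independently and uniformly. A *tree* is a nonempty prefix-closed set of binary words of length at most $D$. The *argument* of a nonempty word $hb$ in row $i$ is the pair $(g_i(h),b)$.

Consider triples $(i,u,v)$, where $u\ne v$ are words of equal length. A set of such triples is *clean* if the following hold for every row $i$.

1. $g_i(u)=g_i(v)$ for each triple $(i,u,v)$.
2. Distinct words of equal length that occur in triples of row $i$ have distinct arguments.
3. The word $u$ of a triple $(i,u,v)$ occurs in no other triple of row $i$.

**Few Collisions in Small Trees.** A fixed set of $e$ triples is clean with probability at most $N^{-e}$. To see this, expose the tables in order of word length. The earlier tables determine the arguments at the next length. If (2) holds for them, then the values at that length are independent and uniform. By (3), the equalities in (1) then hold independently, each with probability $1/N$.

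There are at most $4^s$ trees with $s$ words, and each supports at most $ks^2$ triples. Let $s\le(D+1)M$ and $e=\lceil4s/\beta\rceil$. The probability that some tree with $s$ words supports a clean set of $e$ triples is at most
$$4^s\,(ks^2/N)^e\le4^s\,2^{-\beta e}\le4^{-s}.$$
These bounds sum to less than $1$, and subsets of clean sets are clean. So we can fix tables such that every tree $U$ with at most $(D+1)M$ words supports only clean sets of size at most $4|U|/\beta$.

**Counting Merged Words.** Let $A$ be a nonempty set of at most $M$ words of length $m\le D$, and let $U$ be the tree of their prefixes. The *weight* of $u\in U$ is the number of words in $A$ with prefix $u$.

In each row $i$ we select *survivors*, length by length. The empty word survives. The *candidates* at the next length are the children in $U$ of survivors. Among candidates with the same value of $g_i$, one word $v$ of maximum weight survives. For every other such candidate $u$ we record the triple $(i,u,v)$.

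Survivors of equal length have distinct values, so candidates of equal length have distinct arguments. Hence the recorded triples form a clean set.

Every word of $A$ either survives in row $i$ or has a prefix $u$ with a recorded triple $(i,u,v)$. So $\sum_i(|A|-|g_i(A)|)$ is at most the total weight of the words $u$ over all recorded triples.

For $\ell\ge1$, let $U_\ell$ be the prefix-closed set of words of weight at least $\ell$. If $(i,u,v)$ is recorded and $u\in U_\ell$, then also $v\in U_\ell$. There are thus at most $4|U_\ell|/\beta$ recorded triples with $u\in U_\ell$. It follows that
$$\sum_{i=1}^k\bigl(|A|-|g_i(A)|\bigr)\le\frac4\beta\sum_{\ell\ge1}|U_\ell|=\frac4\beta(m+1)|A|\le\frac{k|A|}{16}.$$

At most $2(|A|-|g_i(A)|)$ words fail to be isolated in row $i$. By averaging, some word fails in at most $k/8$ rows. ∎

## B Proof of Lemma 23

A *relation* of arity $j\le k$ consists of a tuple of $j$ colors occurring in $G$ or $H$, called its *sort*, and a set of tuples of this sort in each of the two graphs. A formula defines a relation if it does so on both graphs. Since color classes are bounded, there are $O(n^j)$ relations of arity at most $j$.

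**Stages.** Relations definable without quantifiers have stage $0$. A relation has stage at most $r+1$ if it is defined by an $\mathsf L^{k+t}$-formula of quantifier depth at most $k$ that may use relations of stage at most $r$ as additional atoms, applied to distinct variables. Its *stage* is the least such number, if there is one. By substitution, a relation of stage $r$ has an $\mathsf L^{k+t}$-definition of quantifier depth at most $kr$.

Every relation definable in $\mathsf L^{k+1}$ has a stage. This follows by induction on formulas, because a subformula that starts with a quantifier has at most $k$ free variables and is the union of its restrictions to sorts. In particular, a distinguishing sentence, viewed as a relation of arity $0$, has a stage.

If no relation has stage exactly $r$, then none has a larger stage. Let $N_j$ be the number of integers that are the stage of some relation of arity at most $j$. It suffices to show that $N_k=O(n^\mu)$. We have $N_2=O(n^2)$ and $\mu\ge2$.

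**Reducing the Arity.** Let $3\le j\le k$ and $s=\min\{k+t-j,\lfloor(j-1)/2\rfloor\}$. Then $s\ge1$, $2s<j$, $j+s\le k+t$, and
$$j-s=\max\{2j-k-t,\lfloor j/2\rfloor+1\}\le\mu.$$
Write $j$-tuples as $(\bar y,\bar z)$ with $|\bar z|=s$, and number the vertices within each color class of each graph.

The *pattern* of a $j$-ary relation records three things: the colors of $\bar y$, the sizes in both graphs of the color classes of $\bar z$, and the two sets of tuples with every vertex replaced by its number. There are $O(n^{j-s})$ patterns.

Suppose that $P$ and $P'$ have the same pattern, that $P'$ has stage $r$, and that $P$ has stage at most $r-2$. On the sort given by the last $s$ colors of $P$ and of $P'$, define
$$L(\bar z,\bar z')\;:\Longleftrightarrow\;\forall\bar y\,\bigl(P(\bar y,\bar z)\leftrightarrow P'(\bar y,\bar z')\bigr).$$
This formula uses $j+s\le k+t$ variables, so $L$ has stage at most $r+1$. Its arity is $2s<j$.

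Because the patterns agree, every $\bar z'$ is related by $L$ to the tuple $\bar z$ with the same numbers. Hence
$$P'(\bar y,\bar z')\iff\exists\bar z\,\bigl(L(\bar z,\bar z')\land P(\bar y,\bar z)\bigr).$$
If $L$ had stage at most $r-2$, then $P'$ would have stage at most $r-1$. So the stage of $L$ is $r-1$, $r$, or $r+1$.

Thus, for each pattern, all but at most two of the stages of its relations are within distance $1$ of a stage counted by $N_{j-1}$. We obtain $N_j\le O(n^\mu)+3N_{j-1}$, and induction gives $N_k=O(n^\mu)$. ∎
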